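\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\IndCoh}{IndCoh}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
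\newcommand{\mr}{\mathrm}
\newcommand{\mf}{\mathfrak}
\newcommand{\mbf}{\mathbf}
\newcommand{\ms}{\mathsf}
\newcommand{\msc}{\mathscr}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{Finite Langlands correspondence via coherent sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct the finite Langlands correspondence for every connected reductive group compatibly with the tame categorical local Langlands correspondence. The compatibility determines the L-packets, and it determines their parametrization once base points are chosen. This proves the first assertion of a conjecture of Imai and corrects the second one, which we show to be false.
\end{abstract}

\section{Introduction}

Let $G$ be a connected reductive group over a finite field $k$ of characteristic $p$ with $q$ elements. Imai and Vogan \cite{IV} define a set $\Phi(G)_{\mr{sp}}$ of special L-parameters of $G$, and a finite group $A_{\varphi}$ for each $\varphi \in \Phi(G)_{\mr{sp}}$. Imai describes the category of representations of $G(k)$ in \cite[Theorem 4.5]{Ima}. From this he deduces in \cite[Theorem 5.3]{Ima} the finite Langlands correspondence, which parametrizes the irreducible representations by pairs $(\varphi,\rho)$ with $\rho \in \Irr(A_{\varphi})$. See \cite{Mac} for $\GL_n$, and \cite{LY}, \cite{Ete}, \cite{Sol}, \cite{AM} for related forms of the Jordan decomposition. In \cite{Ima} the correspondence is not characterized by any property, and its compatibility with the local Langlands correspondence is left as a conjecture. In this paper we strengthen it in both respects.

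We put $\Lambda=\ol{\mb{Q}}_{\ell}$ with $\ell \neq p$. Let $F$ be a non-archimedean local field with residue field $k$, and let $\mc{G}$ be a reductive group scheme over $\mc{O}_F$ lifting $G$. Let $\mc{X}$ be the stack of tame L-parameters of $\mc{G}_F$ over $\Lambda$. For a finite dimensional representation $\pi$ of $G(k)$ over $\Lambda$, Zhu's tame categorical local Langlands correspondence \cite{Zhu} sends $\cInd_{\mc{G}(\mc{O}_F)}^{\mc{G}(F)} \pi$ to a coherent sheaf $\mc{S}_{\pi}$ on $\mc{X}$. We normalize it by a Whittaker datum of $G$ as in \cite[\S 6]{Ima}.

Let $\varphi \in \Phi(G)_{\mr{sp}}$. The parameters with the same inertia and monodromy as $\varphi$ form a locally closed substack $\mc{X}_{\varphi_0} \subset \mc{X}$. Those equivalent to $\varphi$ form an open and closed substack $\mc{X}_{\varphi} \subset \mc{X}_{\varphi_0}$, on which a representation $\rho$ of $A_{\varphi}$ gives a vector bundle $V(\rho)$. Letting the monodromy degenerate, we get a closed subset $\mc{X}_{\leq \varphi} \subset \mc{X}$. Precise definitions are in Section \ref{sec:par}.

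\begin{thm}[Theorem \ref{thm:cat}]\label{thm:A}
There are line bundles $\mc{E}_{\varphi}$ on $\mc{X}_{\varphi}$ and an equivalence
\[
\Rep(G(k)) \cong \bigoplus_{\varphi \in \Phi(G)_{\mr{sp}}} \Rep(A_{\varphi})
\]
with the following property. If $\pi$ corresponds to $\rho \in \Rep(A_{\varphi})$, then $\mc{S}_{\pi}$ is supported on $\mc{X}_{\leq \varphi}$, and its restriction to $\mc{X}_{\varphi_0}$ is functorially isomorphic to $\mc{E}_{\varphi} \otimes V(\rho)$ extended by zero.
\end{thm}

There is no assumption on $p$, on the center of $G$ or on the action of Frobenius, and the exceptional cells are included. The property in the theorem characterizes the correspondence.

\begin{thm}[Theorem \ref{thm:LC}]\label{thm:B}
For each $\pi \in \Irr(G(k))$ there is a unique $\varphi=\mc{L}_G(\pi) \in \Phi(G)_{\mr{sp}}$ with $\mc{X}_{\varphi} \subset \Supp \mc{S}_{\pi} \subset \mc{X}_{\leq \varphi}$. Every fiber $\mc{L}_G^{-1}(\varphi)$ contains some $\pi_0$ such that $\mc{S}_{\pi_0}$ has rank one on $\mc{X}_{\varphi}$. For any such $\pi_0$, there is a unique bijection $\pi \mapsto \rho_{\pi}$ from $\mc{L}_G^{-1}(\varphi)$ to $\Irr(A_{\varphi})$ such that $\mc{S}_{\pi} \cong \mc{S}_{\pi_0} \otimes V(\rho_{\pi})$ on $\mc{X}_{\varphi}$.
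\end{thm}

In Section \ref{sec:conj} we use these results to settle \cite[Conjecture 6.1]{Ima}. Its assertion on the support of $\mc{S}_{\pi}$ is true. Its formula for the restriction of $\mc{S}_{\pi}$ is true for $\GL_n$, but it fails for the trivial representation of $\SL_2(k)$. In particular, $\mc{E}_{\varphi}$ cannot be removed from Theorem \ref{thm:A}.

Zhu \cite{Zhu} shows that $\mc{S}_{\pi}$ is maximal Cohen--Macaulay and studies it for cuspidal $\pi$ (see also \cite{BMK}). For $\GL_2$ and $\mr{PGL}_2$, see \cite{Hel} and \cite{ZhuCoh}. For unipotent discrete series of exceptional groups, Reeder \cite{Ree} relates the restriction to $\mc{G}(\mc{O}_F)$ with Lusztig's labels.

The main step of the proof is Proposition \ref{prop:cellG}. It realizes the asymptotic Hecke category of a cell by equivariant bimodules over a semisimple algebra on which the kernel of Lusztig's canonical quotient acts by inner automorphisms. We then compute the trace of Frobenius on such bimodules directly. The description of cells by equivariant objects on the square of a finite set was conjectured by Lusztig and developed in \cite{BO} and \cite{BFO}. The use of Springer representations to recognize the canonical quotient follows \cite{BFO} and \cite{LO}. The noncommutative Springer resolution is used to study traces in \cite{Pro} and \cite{Zhu}, and the asymptotic category is related to the trace of Frobenius in \cite{Rv}.

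Our proof does not use the theorems of \cite{Ima}, so it reproves them for connected groups. We do not treat disconnected groups, and we give no closed formula for $\mc{E}_{\varphi}$ in terms of the root datum.

\section{Langlands parameters}\label{sec:par}

We fix $q^{1/2} \in \Lambda$, a lift of Frobenius and a topological generator of the tame inertia group. We write ${}^L G=\wh{G} \rtimes \sigma^{\mb{Z}}$. Both a tame L-parameter of $\mc{G}_F$ and an L-parameter of $G$ of Weil--Deligne type are then given by a triple $(s,e,f)$. Here $s \in \wh{G}$ has finite order prime to $p$, $e$ is a nilpotent element of the Lie algebra $\mf{h}$ of $H=Z_{\wh{G}}(s)$, and $f \in \wh{G}\sigma$ satisfies
\[
fsf^{-1}=s^q, \qquad \Ad(f)e=qe .
\]
We put $\varphi_0=(s,e)$. Let $\wt{H}$ be the group of all $f \in \wh{G}\sigma^m$, $m \in \mb{Z}$, with $fsf^{-1}=s^{q^m}$. It acts on $\mf{h}$ by $q^{-m}\Ad(f)$. Let $Z' \subset Z \subset \wt{Z}$ be the stabilizers of $e$ in $H^{\circ} \subset H \subset \wt{H}$. The subscript $1$ on $\wt{H}$, $\wt{Z}$ and their quotients indicates the part where $m=1$. Let $C$ be the center of $H^{\circ}$.

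Let $W^{\circ}$ be the Weyl group of $H^{\circ}$, and $\mc{B}_e$ the Springer fiber of $e$ for $H^{\circ}$. As a representation of $W^{\circ} \times Z'$, we have $H_{\mr{top}}(\mc{B}_e)=\bigoplus_r E_r \otimes r$ with distinct irreducible representations $E_r$ of $W^{\circ}$. We normalize this so that a regular $e$ gives the trivial representation. Assume that $e$ is special, and let $\mbf{c} \subset W^{\circ}$ be the two-sided cell of $E_1$. Let $\ms{H}_e$ be the sum of the terms for which $E_r$ belongs to $\mbf{c}$, and let $K$ be the kernel of the action of $Z'$ on $\ms{H}_e$. Then $Z'/K$ is Lusztig's canonical quotient \cite[13.1]{Lus84}. It is a product over the simple factors of $\mf{h}$. A factor is trivial in type A, and is an elementary abelian $2$-group in the other classical types. In the exceptional types it is $S_n$ with $n \leq 3$, except that the orbits $F_4(a_3)$ and $E_8(a_7)$ give $S_4$ and $S_5$.

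We put $\ol{A}=Z/K$ and $\wt{A}=\wt{Z}/K$. An element $\varphi \in \Phi(G)_{\mr{sp}}$ consists of the conjugacy class of a pair $\varphi_0$ with $e$ special, and the $\ol{A}$-conjugacy class of an element $\ol{f} \in \wt{A}_1$. We have $A_{\varphi}=Z_{\ol{A}}(\ol{f})$. Let $Z_{\varphi} \subset Z$ be its preimage. We put
\[
\mc{X}_{\varphi_0}=[\wt{Z}_1/Z], \qquad \mc{X}_{\varphi}=[Kf/Z_{\varphi}],
\]
where the actions are by conjugation. Thus $\mc{X}_{\varphi_0}$ is the disjoint union of the $\mc{X}_{\varphi}$ with the given $\varphi_0$. A representation $\rho$ of $A_{\varphi}$ gives a vector bundle $V(\rho)$ on $\mc{X}_{\varphi}$ by inflation. Let $\mc{X}_{\leq \varphi}$ be the set of the conjugates of the parameters $(s,e',f')$ with $e' \in \ol{\Ad(H)e}$ and $f' \in H^{\circ}f$. It is closed, and we see that it is connected by scaling $e'$ to $0$.

We need three lemmas on these groups. We complete $e$ to an $\mf{sl}_2$-triple in $\mf{h}'=[\mf{h},\mf{h}]$. Let $R$ be the centralizer of the triple in $\Aut(\mf{h}')$, and let $\ol{R}$ be its quotient by the subgroup of elements coming from $K$. Then $\ol{R}$ is an extension of a subgroup of $\Out(\mf{h}')$ by $Z'/K$.

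\begin{lem}\label{lem:autlift}
Any homomorphism $\mb{Z}^r \to \ol{R}$ lifts to a homomorphism $\mb{Z}^r \to R$. If $r=2$, there is a lift whose image stabilizes a Borel pair of $\mf{h}'$.
\end{lem}
\begin{proof}
We may assume that $\mb{Z}^r$ permutes the simple factors transitively. Then $R$ and $\ol{R}$ are wreath products. By Shapiro's lemma, the homomorphism is conjugate to one induced from the stabilizer of a factor, and this stabilizer is again free of rank $r$. Lifts and stable Borel pairs can be induced as well. Hence we may assume that $\mf{h}'$ is simple. Let $E \subset \ol{R}$ be the image. It suffices to find a commutative subgroup of $R$ whose image contains $E$, and which stabilizes a Borel pair if $r=2$.

If $E$ is cyclic, we lift a generator to a semisimple element and use \cite[Theorem 7.5]{Ste}. This covers the types A, $G_2$ and $E_7$. Assume that $E$ is not cyclic.

In the types $F_4$ and $E_8$, the orbit is $F_4(a_3)$ or $E_8(a_7)$, and $R=\ol{R}$. The group is simply connected, so two commuting semisimple elements lie in a maximal torus.

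In type $E_6$, the orbit is $A_2$, $D_4(a_1)$ or $E_6(a_3)$, with reductive centralizer $A_2^2.2$, $T_2.S_3$ or $S_2$ in the adjoint group. We take the triple in the subalgebra $\mf{f}_4$ fixed by a pinned involution $\delta$. There its orbit is $A_2$, $F_4(a_3)$ or $F_4(a_2)$, and its centralizer in $F_4$ is $A_2.2$, $S_4$ or $S_2$. This centralizer surjects onto $Z'/K$. Indeed, in the first case its non-identity component acts non-trivially on the subalgebra $\mf{sl}_3$ containing the triple, which is centralized by $A_2^2$. In the second case the kernel of $S_4 \to S_3$ is abelian, and the third case is clear. Hence $\ol{R}=Z'/K \times \langle \delta \rangle$, and $E$ is the image of $\langle t,\delta \rangle$ for a semisimple $t \in F_4$. A Borel pair of $F_4$ whose torus contains $t$ gives the required Borel pair.

In type $D_4$ we have $\lvert Z'/K \rvert \leq 2$, so the image of $E$ in $\Out(\mf{h}')$ has order at most $2$. Thus in every classical type $E$ comes from the isometry group of a symplectic or orthogonal space $V$. We take an orthogonal decomposition $V=V_1 \oplus \cdots \oplus V_n \oplus V'$ under $\mf{sl}_2$. Here the $V_i$ are irreducible of weakly decreasing dimensions, and $V'$ has no non-degenerate irreducible submodule. Let $x_i$ act by $-1$ on $V_i$ and by $1$ on the other summands. These elements generate the component group of the centralizer of the triple. If $V$ is symplectic, they lie in one torus.

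If $V$ is orthogonal, each $\dim V_i$ is odd, and $x_ix_{i+1}$ is trivial in the canonical quotient when $i \not\equiv n \bmod 2$ (see \cite[\S 5]{Som}). So we may use the group generated by $x_n$ and the $x_ix_{i+1}$ with $i \equiv n \bmod 2$. It acts by scalars on $V_n$, on these $V_i \oplus V_{i+1}$, and on the orthogonal complement of their sum. At most two of these spaces have odd dimension. Choosing a maximal family of hyperbolic pairs in each of them, we obtain a stable Borel pair.
\end{proof}

\begin{lem}\label{lem:lift}
\begin{enumerate}
\item Finitely many commuting elements of $\wt{A}$ have lifts in $\wt{Z}$ whose commutators lie in $C$.
\item Commuting elements $\ol{f} \in \wt{A}_1$ and $a \in \ol{A}$ have commuting lifts in $\wt{Z}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\wt{R} \subset \wt{H}$ be the centralizer of the triple for the action $\Ad$, and let $\lambda$ be the cocharacter of the triple. The homomorphism $\wt{R} \to \wt{Z}$, $f \mapsto f\lambda(q^{m/2})$, is surjective modulo the unipotent radical of $Z$. So we may replace $\wt{Z}$ by $\wt{R}$. The map $\wt{R} \to R$ sends $K \cap \wt{R}$ onto the kernel of $R \to \ol{R}$, and its kernel on $K \cap \wt{R}$ is $C$. Hence the first claim follows from Lemma \ref{lem:autlift}.

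For the second claim, we get in this way lifts $f,z$ which normalize a Borel pair of $H^{\circ}$, with torus $T$, and such that $\zeta=fzf^{-1}z^{-1} \in C$. Multiplying $f$ and $z$ by elements of $C$, we can change $\zeta$ by any element of $(f-1)C \cdot (z-1)C$. So it suffices to show $\chi(\zeta)=1$ for each character $\chi$ of $C$ fixed by $f$ and $z$.

Among the characters of $T$ extending $\chi$, there is a unique minimal one $\nu$ which is dominant for $H^{\circ}$. It is fixed by $f$ and $z$. Let $L \supset T$ be the Levi subgroup of $\wh{G}$ whose coroots are those orthogonal to $\nu$. The stabilizer of $\nu$ in the Weyl group of $\wh{G}$ is the Weyl group of $L$, so $z \in L$. Further, $\nu$ extends uniquely to a character of $L$, which is fixed by $f$. Therefore $\chi(\zeta)=\nu(fzf^{-1})\nu(z)^{-1}=1$.
\end{proof}

\begin{lem}\label{lem:Bog}
Assume that $\wh{G}$ is the product of an adjoint group and a torus. Then a central extension of $A_{\varphi}$ by $\Lambda^{\times}$ splits if commuting elements of $A_{\varphi}$ have commuting lifts.
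\end{lem}
\begin{proof}
The claim says that the Bogomolov multiplier of $A_{\varphi}$ is trivial. This property passes to direct products, and it holds if it holds for all Sylow subgroups. By \cite[Lemma 4.9]{Bog}, it holds for any group having an abelian normal subgroup with cyclic quotient. Subgroups of a group of this form are again of this form.

The group $\ol{A}$ is a product of groups $\ol{A}_i$ over the simple factors of $\wh{G}$, and these are permuted by $\ol{f}$. So $A_{\varphi}$ is a direct product of groups each of which embeds in one $\ol{A}_i$. Hence it suffices to show, for simple $\wh{G}$, that the Sylow subgroups of $\ol{A}$ have the above form.

This is true for $S_4$ and $S_5$. Otherwise $Z'/K$ has abelian Sylow subgroups, and $Z/Z'$ embeds in $\pi_1(\wh{G})$. This settles the case where $\pi_1(\wh{G})$ is cyclic. In the remaining case $\wh{G}=\mr{PSO}_{4n}$. The centralizer in $\mr{SO}_{4n}$ of $e$ and a lift of $s$ has abelian component group, and its image in $Z$ has index at most $2$.
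\end{proof}

\section{Hecke categories}\label{sec:Hecke}

In this section we state the results which we quote, and we compare the Hecke category of $G$ with the one attached to $H^{\circ}$.

Let $U$ be the unipotent radical of a Borel subgroup of $G$, and $W$ the Weyl group. Let $\msc{H}$ be the category of monodromic sheaves on $U \backslash G_{\ol{k}}/U$, with the convolution $*$ and the Frobenius autoequivalence $\phi$. It is a sum of categories $\msc{H}_s$ indexed by the $W$-orbits of elements $s \in \wh{T}$ of finite order prime to $p$. Here we identify monodromies with elements of $\wh{T}$ as in \cite{Zhu}. For $x \in W \times Ws$, we have a simple perverse sheaf $\IC_x$ and a cofree monodromic standard object $\Delta_x$ in $\msc{H}_s$. The Deligne--Lusztig induction $\Ch$ identifies the derived category of representations of $G(k)$ with the categorical trace of $\phi$ on $\msc{H}$ (\cite[Theorem 4.97]{Zhu}). In particular, there are natural isomorphisms
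\begin{equation}\label{eq:cyc}
\Ch(\mc{F} * \mc{F}') \cong \Ch(\mc{F}' * \phi\mc{F}).
\end{equation}

For a two-sided cell $\mf{c} \subset W \times Ws$, let $\msc{H}_{\mf{c}}$ be the corresponding subquotient of the constructible part of $\msc{H}_s$. Let $\mc{J}_{\mf{c}} \subset \msc{H}_{\mf{c}}$ consist of the finite direct sums of the $\IC_x$ with $x \in \mf{c}$. The first two facts below are due to Lusztig \cite[\S\S 5--6]{Lus17}.
\begin{enumerate}
\item[(L1)] Take the largest degree in which some $\IC_x * \IC_{x'}$ with $x,x' \in \mf{c}$ has non-zero perverse cohomology in $\msc{H}_{\mf{c}}$. The cohomology in this degree defines a product $\otimes$ on $\mc{J}_{\mf{c}}$, the truncated convolution. Its Grothendieck ring is the asymptotic ring of $\mf{c}$.
\item[(L2)] We have $\Rep(G(k))=\bigoplus_{\mf{c}} \Rep_{\mf{c}}$, where $\mf{c}$ runs through the $\phi$-stable cells. For $x$ in any cell $\mf{c}$, the constituents of $\Ch(\IC_x)$ belong to cells $\leq \mf{c}$. Let $\mf{c}$ be $\phi$-stable, and take the largest degree in which some $\Ch(M)$ with $M \in \mc{J}_{\mf{c}}$ has a non-zero $\mf{c}$-part. Let $P(M)$ be the $\mf{c}$-part of $\Ch(M)$ in this degree. Then every simple object of $\Rep_{\mf{c}}$ occurs in some $P(M)$, and
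\[
\dim \End(P(M))=\sum_{N \in \Irr \mc{J}_{\mf{c}}} \dim \Hom(M \otimes \phi N, N \otimes M).
\]
\item[(L3)] The asymptotic ring of $\mbf{c} \subset W^{\circ}$ is isomorphic, as a based ring, to the convolution ring of $(Z'/K)$-equivariant vector bundles on the square of a finite set (\cite[Theorem 4]{BFO}, \cite{Ost}, \cite[(13.1.3)]{Lus84}).
\end{enumerate}
In (L1) and (L2) we may take the direct images over $G/U$ or over the flag variety. These differ by a torsor under a torus, which only shifts the top degree. In particular, the cohomology in (L1) is semisimple by the decomposition theorem.

Let $\mc{Y}$ be the disjoint union, over the classes of $s$, of the completions of $\wh{G}/\wh{G}$ along the elements with semisimple part conjugate to $s$. Let $\wt{\mc{Y}}$ be its preimage in $\wh{B}/\wh{B}$, and put $\St=\wt{\mc{Y}} \times_{\mc{Y}} \wt{\mc{Y}}$. The stack $\mc{X}$ is the fixed point stack of Frobenius on $\mc{Y}$. For $\mc{K} \in \IndCoh(\St)$, we define $\Ch^{\mr{spec}}(\mc{K})$ by pulling $\mc{K}$ back to $\wt{\mc{Y}} \times_{\mc{Y}} \mc{X}$ along the graph of $f$ and pushing forward to $\mc{X}$. The $!$-pullback and the $*$-pullback agree here, since $\wh{B}/\wh{B}$ is smooth of dimension $0$ with trivial canonical bundle. Thus $\Ch^{\mr{spec}}(\mc{K})$ is the trace, relative to $\mc{X}$, of the endofunctor $\mc{K} \circ f$ of $\QCoh(\wt{\mc{Y}} \times_{\mc{Y}} \mc{X})$, and it has the usual cyclic symmetry of a trace (see \cite{BFN}). We use the following from \cite{Zhu}.
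\begin{enumerate}
\item[(Z1)] The equivalence of \cite[Theorem 5.1]{Zhu} restricts to a fully faithful $\phi$-equivariant monoidal functor $\mb{B} \colon \msc{H} \to \IndCoh(\St)$. It sends $\Delta_x$ to the dualizing complex of the irreducible component indexed by $x$. For $s=1$ it is the functor of \cite{Bez}.
\item[(Z2)] There is a natural isomorphism $\mc{S}_{\Ch(\mc{F})} \cong \Ch^{\mr{spec}}(\mb{B}\mc{F})$ which carries \eqref{eq:cyc} to the cyclic symmetry. Indeed, the correspondence is defined as the trace of the above equivalence, and the compact induction is the trace of the inclusion of $\msc{H}$ in the affine Hecke category (see also \cite[\S 3.2]{SY}).
\item[(Z3)] The functor $\pi \mapsto \mc{S}_{\pi}$ is t-exact (\cite[Theorem 5.10]{Zhu}). It sends the Gelfand--Graev representation of the Whittaker datum to $\mc{O}_{\mc{X}}$.
\end{enumerate}

Let $\wt{\mf{h}} \to \mf{h}$ be the Grothendieck--Springer map, and put $\St_{\mf{h}}=\wt{\mf{h}} \times_{\mf{h}} \wt{\mf{h}}$. For $v \in W^{\circ}$, let $\mc{K}_v$ be the image of $\IC_v$ under Bezrukavnikov's equivalence for the split group dual to $H^{\circ}$. It is a complex on $\St_{\mf{h}}/H^{\circ}$.
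\begin{enumerate}
\item[(B1)] There is a tilting bundle on $\wt{\mf{h}}$ whose endomorphism algebra $\msc{A}$, the noncommutative Springer resolution, is finite projective over $\mc{O}(\mf{h})$ (\cite[\S 1.5]{BM}). It identifies complexes on $\wt{\mf{h}}$ with complexes of $\msc{A}$-modules, linearly over $\mc{O}(\mf{h})$. Hence it identifies complexes on $\St_{\mf{h}}$ with complexes of $\msc{A}$-bimodules, and the convolution with $\otimes^{\mr{L}}_{\msc{A}}$.
\item[(B2)] Let $O=\Ad(H^{\circ})e$. The complex $\mc{K}_v$ is supported over $\ol{O}$ if $v \in \mbf{c}$, and over $\ol{O} \setminus O$ if $v$ lies in a smaller cell. Let $v \in \mbf{c}$. Away from $\ol{O} \setminus O$, and up to a shift depending only on $\mbf{c}$, the complex $\mc{K}_v$ is the direct image of an equivariant bimodule on $O$. Its fiber $M_v$ at $e$ is a simple $Z'$-equivariant bimodule over the fiber $\msc{A}_e$, and the $M_v$ are pairwise non-isomorphic.
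\end{enumerate}
Statement (B2) is what \cite[Theorems 54 and 55]{Bez} say about simple objects (see also \cite{BL}). The affine cell containing $\mbf{c}$ corresponds to $O$ by \cite[Theorem 4.8]{Lus89}.

We may take the tilting bundle to be pulled back from $\wt{\mf{h}'}$ and equivariant under $\Aut(\mf{h}') \times \mb{G}_{\mr{m}}$. For this, we tensor each indecomposable summand with a representation of the simply connected group which cancels its central character, and then sum over the pinned automorphisms. This changes only the multiplicities of the summands, because the associated t-structure is unique \cite[Theorem 1.5.1]{BM}. In this way $\wt{H}$ acts on $\msc{A}$, and $C$ acts trivially on the bundle.

Let $\Pi$ be the set of connected components of the variety of Borel subgroups of $\wh{G}$ containing $s$. Each component is the flag variety of $H^{\circ}$, and $\pi_0(H)$ acts freely on $\Pi$. The map $e' \mapsto s\exp(e')$ identifies the parts of $\mc{Y}$, $\wt{\mc{Y}}$ and $\St$ over $s$ with the completions along the nilpotent cone of
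\[
\mf{h}/H, \qquad (\Pi \times \wt{\mf{h}})/H, \qquad (\Pi^2 \times \St_{\mf{h}})/H .
\]
When $\wt{H}_1$ is non-empty, Frobenius is induced by any of its elements. Comparing irreducible components, we get a bijection
\[
W \times Ws \cong (\Pi^2 \times W^{\circ})/\pi_0(H).
\]
A two-sided cell $\mf{c}$ consists of the triples $(i,j,v)$ with $v$ in a given $\pi_0(H)$-orbit of two-sided cells of $W^{\circ}$ (\cite[11.4]{LY}). So the cells correspond to the conjugacy classes of pairs $\varphi_0$ with $e$ special, and $\mf{c}$ is $\phi$-stable if and only if $\wt{Z}_1$ is non-empty.

\begin{lem}\label{lem:block}
Let $(i,j,v)$ represent $x$. Then $\mb{B}(\IC_x)$ is supported on the copy of $\St_{\mf{h}}/H^{\circ}$ given by $(i,j)$, where it is isomorphic to $\mc{K}_v$. The complexes $\mc{K}_v$ are compatible with central isogenies of $H^{\circ}$, and $C$ acts trivially on them.
\end{lem}
\begin{proof}
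By (Z1), the objects $\Delta_{(i,j,v)}$ with $v \in W^{\circ}$ generate a direct factor of $\msc{H}_s$. This factor and the unipotent Hecke category of the group dual to $H^{\circ}$ are both embedded in $\IndCoh(\St_{\mf{h}}/H^{\circ})$. The two families of generators $\Delta$ have the same images, so the two categories are identified.

The ring $\End(\Delta_x)$ is a power series ring, and the ordinary standard object is the Koszul complex of $\Delta_x$ on generators of its maximal ideal. Hence the ordinary standard objects correspond. They determine the perverse t-structure, and their heads are the simple objects. This proves the first claim. The same argument applies to the pullback along a central isogeny, which is fully faithful. Finally, $C$ acts trivially on the generators.
\end{proof}

\section{Equivariant bimodules}\label{sec:bimod}

In this section $Z$ is any linear algebraic group acting on a finite dimensional semisimple algebra $D$ over $\Lambda$. Let $L_y$, $y \in Y$, be the simple $D$-modules. All bimodules are finite dimensional, and their tensor products are taken over $D$. We write a bimodule as
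\[
M=\bigoplus_{y,y'} L_y \otimes_{\Lambda} M_{yy'} \otimes_{\Lambda} L_{y'}^* ,
\]
and put $\lvert M \rvert=\sum \dim M_{yy'}$. We say that $M$ has full support if no $M_{yy'}$ is zero. The linear dual $M^*$ is both a left and a right dual of $M$.

\begin{defn}
An inner datum is a closed normal subgroup $K \subset Z$ of finite index, together with a $Z$-equivariant homomorphism $\iota \colon K \to D^{\times}/\Lambda^{\times}$ such that each $\gamma \in K$ acts on $D$ as the conjugation by $\iota(\gamma)$. We write $\mc{J}(K,\iota)$ for the category of $Z$-equivariant bimodules on which each $\gamma \in K$ acts as the conjugation by $\iota(\gamma)$.
\end{defn}

\begin{lem}\label{lem:recog}
Let $\mc{J}$ be the category of finite direct sums of objects from a finite set of simple $Z$-equivariant bimodules. Assume that $\mc{J}$ is stable under tensor products and duals, and contains an object with full support. Then $\mc{J}=\mc{J}(K,\iota)$ for an inner datum $(K,\iota)$.
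\end{lem}
\begin{proof}
Let $Z_y$ be the stabilizer of $y$. The functor $M \mapsto M_{yy}$ identifies the equivariant bimodules supported on the orbit of $(y,y)$ with the representations of $Z_y$. The $M_{yy}$ with $M \in \mc{J}$ form a semisimple tensor subcategory of $\Rep(Z_y)$ with duals and with finitely many simple objects. So it is $\Rep(Z_y/K_y)$ for a normal subgroup $K_y$ of finite index. In particular $D \in \mc{J}$.

Let $\gamma \in K_y$, and take $M \in \mc{J}$ with full support. For any $N \in \mc{J}$, the element $\gamma$ acts trivially on
\[
(M \otimes N \otimes M^*)_{yy}=\bigoplus_{y',y''} M_{yy'} \otimes_{\Lambda} N_{y'y''} \otimes_{\Lambda} M_{yy''}^* .
\]
Taking $N=D$, we see that $\gamma$ fixes $Y$ pointwise. So it acts on $D$ as the conjugation by some $b \in D^{\times}$. Dividing its action by this conjugation, we get operators on all the spaces $N_{y'y''}$. The case $N=D$ shows that the operator on $M_{yy'}$ is a scalar. We rescale the components of $b$ to make these scalars $1$. Then the operators on all $N_{y'y''}$ are trivial. Thus $\gamma$ acts on every object of $\mc{J}$ as the conjugation by $b$.

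It follows that $K=K_y$ is independent of $y$, and hence normal in $Z$. As $M$ has full support, $b$ is unique up to a scalar. So $\iota(\gamma)=b$ defines an inner datum, and $\mc{J} \subset \mc{J}(K,\iota)$.

Let $N$ be a simple object of $\mc{J}(K,\iota)$, and let $N'$ be the part of $N \otimes M^*$ supported on the diagonal. It is non-zero, and it lies in $\mc{J}$ because $K$ acts trivially on each $N'_{yy}$. By adjunction $N$ embeds in $N' \otimes M$. Hence $N \in \mc{J}$.
\end{proof}

We fix an inner datum and put $\mc{J}=\mc{J}(K,\iota)$ and $\ol{A}=Z/K$. In the crossed product algebra $D \rtimes Z$, consider the elements $b^{-1}\gamma$, where $\gamma \in K$ and $b \in D^{\times}$ lifts $\iota(\gamma)$. They commute with $D$ and form a central extension
\[
1 \to \Lambda^{\times} \to \wt{K} \to K \to 1 .
\]
For a bimodule $X$, we put ${}^z X=Dz \otimes X \otimes Dz^{-1}$. The conjugation by a lift of $\gamma$ in $\wt{K}$ gives a canonical isomorphism ${}^z X \cong {}^{\gamma z}X$. So $\ol{A}$ acts on the monoidal category of bimodules, and $\mc{J}$ is the category of $\ol{A}$-equivariant objects. The functor $\Ind X=\bigoplus_{a \in \ol{A}} {}^a X$ is left and right adjoint to the forgetful functor.

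We put $X_0=\bigoplus_{y,y'} L_y \otimes_{\Lambda} L_{y'}^*$ and $M_0=\Ind X_0$. A simple object $N$ occurs $\lvert N \rvert$ times in $M_0$. Hence
\begin{equation}\label{eq:count}
\sum_{N \in \Irr \mc{J}} \lvert N \rvert^2=\lvert \ol{A} \rvert \, \lvert Y \rvert^2 .
\end{equation}

\begin{rem}\label{rem:FP}
The based ring $K_0(\mc{J})$ determines $\lvert \ol{A} \rvert$. Indeed, a simple summand of the unit is given by an orbit $Y_0 \subset Y$, and it cuts out the subring of objects supported on $Y_0^2$. On this subring $N \mapsto \lvert N \rvert/\lvert Y_0 \rvert$ is a positive character. So the Frobenius--Perron dimension of the subring is $\lvert \ol{A} \rvert$ by \eqref{eq:count} for $Y_0$.
\end{rem}

Now let $\wt{Z}$ be an extension of $\mb{Z}$ by $Z$, with $\wt{Z}_1$ the fiber over $1$. Assume that the action on $D$ extends to $\wt{Z}$ and preserves $(K,\iota)$. Then $\wt{A}=\wt{Z}/K$ acts on bimodules as above. For $M \in \mc{J}$, the object $\phi M={}^f M$ is independent of $f \in \wt{Z}_1$. For a bimodule $X$, we put
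\[
Q(X)_f=(X \otimes Df)/[D,X \otimes Df].
\]
Rotating the factors, we get isomorphisms $c \colon Q(X \otimes X')_f \to Q(X' \otimes {}^f X)_f$. For $M \in \mc{J}$, the spaces $Q(M)_f$ form a $Z$-equivariant vector bundle $Q(M)$ on $\wt{Z}_1$, and we get $c \colon Q(M \otimes N) \cong Q(N \otimes \phi M)$.

This bundle has a larger group of symmetries. Let $z \in Z$, let $\kappa \in \wt{K}$ lie over $\gamma$, and put $f'=\gamma zfz^{-1}$. We define
\begin{equation}\label{eq:transport}
Q(X)_f \to Q({}^z X)_{f'}; \quad m \otimes f \mapsto zmz^{-1} \otimes \kappa zfz^{-1}.
\end{equation}
This map is natural in $X$. It commutes with $c$, because the canonical isomorphism ${}^{zf}X \cong {}^{f'z}X$ is the conjugation by $\kappa$. For $M \in \mc{J}$, these maps give an action of $\Gamma=\wt{K} \rtimes Z$ on $Q(M)$ in which $\Lambda^{\times}$ acts by scalars.

The $\Gamma$-orbits in $\wt{Z}_1$ are the preimages of the $\ol{A}$-conjugacy classes in $\wt{A}_1$. We put $A_f=Z_{\ol{A}}(\ol{f})$. The stabilizer $\Gamma_f$ is a central extension by $\Lambda^{\times}$ of the preimage of $A_f$ in $Z$. For $\kappa=b^{-1}\gamma \in \wt{K}$, it contains the element
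\begin{equation}\label{eq:kernel}
(f\kappa f^{-1}\kappa^{-1},\gamma).
\end{equation}
This element sends $m \otimes f$ to $bmb^{-1} \otimes bfb^{-1}$, which equals $m \otimes f$ in $Q(M)_f$. On the other hand, $\Gamma_f$ permutes the summands of
\begin{equation}\label{eq:QM0}
Q(M_0)_f=\bigoplus_{a \in \ol{A}} Q({}^a X_0)_f
\end{equation}
through the translation action of $A_f$, and each summand has dimension $\lvert Y \rvert$. Hence the elements \eqref{eq:kernel} form the kernel of the action of $\Gamma_f$ on $Q(M_0)_f$. The quotient $\wh{A}_f$ of $\Gamma_f$ by this kernel is a central extension of $A_f$ by $\Lambda^{\times}$. Its isomorphism class depends only on $Kf$. We call a representation of $\wh{A}_f$ genuine if $\Lambda^{\times}$ acts by the identity character.

\begin{prop}\label{prop:trace}
\begin{enumerate}
\item Every genuine irreducible representation of $\wh{A}_f$ occurs in $Q(M_0)_f$, and
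\[
\dim \End_{\Gamma}(Q(M_0))=\sum_{N \in \Irr \mc{J}} \dim \Hom(M_0 \otimes \phi N,N \otimes M_0).
\]
\item For $M \in \mc{J}$, any element of $\End_{\Gamma}(Q(M))$ is a sum of composites $Q(v) \circ c \circ Q(u)$, where $u \colon M \to N \otimes N'$ and $v \colon N' \otimes \phi N \to M$ are morphisms in $\mc{J}$.
\end{enumerate}
\end{prop}
\begin{proof}
By \eqref{eq:QM0}, the space $Q(M_0)_f$ is a sum of $\lvert \ol{A} \rvert \lvert Y \rvert/\lvert A_f \rvert$ copies of the genuine regular representation. The sum of $1/\lvert A_f \rvert$ over the $\ol{A}$-conjugacy classes in $\wt{A}_1$ is $1$. So the left hand side of the formula is $\lvert \ol{A} \rvert^2 \lvert Y \rvert^2$. By adjunction, the term for $N$ on the right hand side is $\lvert \ol{A} \rvert$ times the dimension of the space of bimodule maps $X_0 \otimes \phi N \to N \otimes X_0$. This dimension is $\lvert N \rvert^2$. The first claim follows from \eqref{eq:count}.

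We fix $f$ and a linear endomorphism $\xi$ of $Q(M)_f$. We define $\mr{Av}(\xi) \in \End_{\Gamma}(Q(M))$ by
\[
\mr{Av}(\xi)_{f'}=\sum_{a \in \ol{A},\ a\ol{f}a^{-1}=\ol{f'}} t_a \xi t_a^{-1},
\]
where $t_a \in \Gamma$ is any element over $a$ which carries $f$ to $f'$. As $f$ and $\xi$ vary, these elements span $\End_{\Gamma}(Q(M))$. We have $Q(M)_f=\bigoplus_y (M \otimes Df)_{yy}$. So we may assume that $\xi$ is the rank one operator given by two bimodule maps
\[
M \otimes Df \to L_y \otimes_{\Lambda} L_y^*, \qquad L_{y'} \otimes_{\Lambda} L_{y'}^* \to M \otimes Df .
\]
We put $X=L_y \otimes_{\Lambda} L_{y'}^*$ and $X'=X^* \otimes Df^{-1}$. The two maps become $u_0 \colon M \to X \otimes X'$ and $v_0 \colon X' \otimes {}^f X \to M$, and we have $\xi=Q(v_0) \circ c \circ Q(u_0)$.

We put $N=\Ind X$ and $N'=\Ind X'$. Then
\[
N \otimes N'=\bigoplus_{a,a' \in \ol{A}} {}^a X \otimes {}^{a'}X', \qquad
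N' \otimes \phi N=\bigoplus_{a \in \ol{A},\ g \in \wt{A}_1} {}^a X' \otimes {}^g X .
\]
Let $u$ have the components ${}^a u_0$ for $a'=a$, let $v$ have the components ${}^a v_0$ for $g=a\ol{f}$, and let all other components be zero. These are morphisms in $\mc{J}$. At $f'$, the map $c$ carries the summand $(a,a)$ to the summand $(a,\ol{f'}a)$. The latter is killed by $v$ unless $\ol{f'}a=a\ol{f}$. In that case its contribution is $t_a \xi t_a^{-1}$, since \eqref{eq:transport} is natural and commutes with $c$. Therefore $Q(v) \circ c \circ Q(u)=\mr{Av}(\xi)$.
\end{proof}

\section{Categorical equivalence}

We return to the notation of Sections \ref{sec:par} and \ref{sec:Hecke}. We fix a $\phi$-stable cell $\mf{c}$ and a corresponding pair $\varphi_0=(s,e)$.

\begin{prop}\label{prop:cellH}
There are a $Z'$-equivariant semisimple quotient $D'$ of $\msc{A}_e$ and an inner datum $(K,\iota)$ for the action of $Z'$ on $D'$ such that the $M_v$, $v \in \mbf{c}$, are the simple objects of $\mc{J}(K,\iota)$. Here $K$ is the kernel of the canonical quotient, and $\iota$ is trivial on $C$.
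\end{prop}
\begin{proof}
Let $\mc{J}$ be the category of finite direct sums of the $M_v$. Being simple, the $M_v$ are killed on both sides by the radical of $\msc{A}_e$. We check the assumptions of Lemma \ref{lem:recog}.

The dual of $\IC_v$ for the convolution is a shift of $\IC_{v^{-1}}$. So $\mc{K}_{v^{-1}}$ is a shift of $\RHom_{\msc{A}}(\mc{K}_v,\msc{A})$. The canonical bundle of $\wt{\mf{h}}$ is equivariantly trivial, so Grothendieck duality shows that the bimodule $\msc{A}$ is self-dual over $\mc{O}(\mf{h})$. Hence $\mc{K}_{v^{-1}}$ is a shift of $\RHom_{\mc{O}(\mf{h})}(\mc{K}_v,\mc{O}(\mf{h}))$. The normal bundle of $O$ has equivariantly trivial determinant, as $O$ is symplectic. Therefore $M_{v^{-1}} \cong M_v^*$.

Let $Y$ be the set of simple left modules occurring in some $M_v$, and let $D'$ be the corresponding quotient of $\msc{A}_e$. By the duality just proved, the $M_v$ are $D'$-bimodules. By (B2), the functor from the cell subquotient to complexes of bimodules near $O$ is conservative, and it is t-exact after a shift. The top cohomology of a derived tensor product is the ordinary tensor product, and $M_v \otimes M_v^* \neq 0$. So the truncated convolution corresponds to the tensor product over $D'$. By (L1), the category $\mc{J}$ is stable under tensor products, and $K_0(\mc{J})$ is the asymptotic ring of $\mbf{c}$. Also $D' \in \mc{J}$, since it embeds in $\bigoplus_v M_v \otimes M_v^*$.

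We determine $Y$ by Springer theory. All Grothendieck groups are tensored with $\Lambda$ in this step. The group $W^{\circ}$ acts on $K_0(\msc{A}_e)=K_0(\mc{B}_e)$ by the convolution with the images of the $\Delta_w$. This representation is isomorphic to $H_*(\mc{B}_e)$, compatibly with the action of $Z'$ and with top dimensional cycles (\cite[Theorem 7.1.1]{BMR}, \cite[\S 5.11]{CG}). The constituents of $H_*(\mc{B}_e)$ below the top degree are Springer representations of orbits strictly larger than $O$. They do not belong to $\mbf{c}$ by \cite[Proposition 2.2]{GM}. So the part of $K_0(\msc{A}_e)$ belonging to $\mbf{c}$ is identified with $\ms{H}_e$. The same holds for $K_0(\msc{A}_e^{\mr{op}})$.

The classes of the $\IC_v$, $v \in \mbf{c}$, form a basis of the subquotient $\bigoplus_E \End(E)$ of $\Lambda[W^{\circ}]$, where $E$ runs through the irreducible representations belonging to $\mbf{c}$. Since the convolution is linear over $\mc{O}(\mf{h})$, the map
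\[
\theta \colon \bigoplus_E \End(E) \to K_0(\msc{A}_e) \otimes K_0(\msc{A}_e^{\mr{op}}); \quad [\IC_v] \mapsto [M_v]
\]
is a map of $W^{\circ}$-bimodules. Hence its image lies in $(\ms{H}_e \otimes \ms{H}_e)^{Z'}$.

We claim that this is the whole image. By (Z1), the cycle of the ordinary standard object of $w$ is, up to a common sign, the specialization to the nilpotent cone of the component of $\St_{\mf{h}}$ indexed by $w$. This is the cycle corresponding to $w$ under the isomorphism between $\Lambda[W^{\circ}]$ and the top homology of the Steinberg variety \cite[\S 3.4]{CG}. So $\theta$ is, up to sign, the restriction of cycles over $\ol{O}$ to the fiber over $e$. By \cite[\S 3.5]{CG}, this restriction is a bimodule map onto
\[
(H_{\mr{top}}(\mc{B}_e) \otimes H_{\mr{top}}(\mc{B}_e))^{Z'}=\bigoplus_r \End(E_r).
\]
Taking the part belonging to $\mbf{c}$, we get the claim.

The image of $\theta$ lies in $\Lambda[Y] \otimes \Lambda[Y]$, and $\ms{H}_e$ is self-dual as a representation of $Z'$. So $\ms{H}_e \subset \Lambda[Y]$ in both factors. The image also contains $[D']=\sum_y [L_y] \otimes [L_y^*]$, which gives the opposite inclusions. Thus $\Lambda[Y]=\ms{H}_e$, and the image of $\theta$ is $\Lambda[Y \times Y]^{Z'}$. In particular $\bigoplus_v M_v$ has full support.

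Now Lemma \ref{lem:recog} gives $\mc{J}=\mc{J}(K_1,\iota)$. The group $K_1$ acts trivially on $\Lambda[Y]=\ms{H}_e$, so $K_1 \subset K$. The two groups have the same index in $Z'$ by (L3) and Remark \ref{rem:FP}. Hence $K_1=K$. Finally, $C$ acts trivially on every $M_v$ by Lemma \ref{lem:block}, so $\iota(C)=1$.
\end{proof}

Let $\mf{u} \subset \mf{h}$ be the complement of $\ol{\Ad(H)e} \setminus \Ad(H)e$. We put $D=\prod_{\Pi} D'$, and view $\iota$ as a map to $D^{\times}/\Lambda^{\times}$ diagonally.

\begin{prop}\label{prop:cellG}
The action of $\wt{Z}$ on $\prod_{\Pi} \msc{A}_e$ induces an action on $D$ which preserves $(K,\iota)$. Applying $\mb{B}$, restricting to $\mf{u}$ and shifting, we get an equivalence from $\mc{J}_{\mf{c}}$ to the category $\mc{J}(K,\iota)$ of $Z$-equivariant $D$-bimodules. It is compatible with $\otimes$ and $\phi$.
\end{prop}
\begin{proof}
Let $x \in \mf{c}$. By Lemma \ref{lem:block} and (B2), the object $\IC_x$ gives a $Z$-equivariant bimodule $M_x$ over $\prod_{\Pi} \msc{A}_e$. It is the sum of the $M_v$ placed at $(i,j)$, over the representatives $(i,j,v)$ of $x$ with $v \in \mbf{c}$. Hence $D$ is the quotient acting faithfully on $\bigoplus_x M_x$. This sum has full support, and $\iota(\gamma)$ is the unique element whose conjugation action on it is the action of $\gamma$. The family $\{ M_x \}$ is stable under $\phi$ by (Z1). So $D$ and $\iota$ are preserved by $\wt{Z}$.

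The group $Z/Z'$ acts freely on $\Pi^2$. Therefore a $Z$-equivariant $D$-bimodule supported on the orbit of $(i,j)$ is the same as a $Z'$-equivariant $D'$-bimodule. By Proposition \ref{prop:cellH}, the $M_x$ are exactly the simple objects of $\mc{J}(K,\iota)$, without repetition. The compatibility with $\otimes$ follows as in the proof of that proposition.
\end{proof}

We can now apply Section \ref{sec:bimod} to $D$ and $\wt{Z}$. If $f \in \wt{Z}_1$ represents $\varphi$, then $A_f=A_{\varphi}$.

\begin{prop}\label{prop:split}
The central extension $\wh{A}_f$ of $A_{\varphi}$ splits.
\end{prop}
\begin{proof}
Consider the isogeny $\wh{G} \to \wh{G}_{\mr{ad}} \times \wh{G}/\wh{G}_{\mr{der}}$. It does not change $\mf{h}$ or $\Pi$. By Lemma \ref{lem:block}, it does not change $D$, and it is compatible with $\iota$. So $\wh{A}_f$ is the pullback of the extension attached to the image of $\varphi$. Hence we may assume that Lemma \ref{lem:Bog} applies.

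Let $a,a' \in A_{\varphi}$ commute. We use Lemma \ref{lem:lift} for $\ol{f}$, $a$ and $a'$. After changing $f$ in $Kf$, we get lifts $z,z'$ of $a,a'$ such that the commutators of $f,z,z'$ lie in $C$. Since $\iota(C)=1$, the group $C$ is a $\wt{Z}$-stable subgroup of $\wt{K}$. The stabilizer of $f$ in $C \rtimes Z \subset \Gamma$ maps injectively to $Z$, and its image contains $z$ and $z'$. The commutator of their preimages is the preimage of an element $\zeta \in C$, namely $(f\zeta f^{-1}\zeta^{-1},\zeta)$. This has the form \eqref{eq:kernel}. So $a$ and $a'$ have commuting lifts in $\wh{A}_f$.
\end{proof}

For each $\varphi$, we choose a representative $f$ and a genuine character $\chi_{\varphi}$ of $\wh{A}_f$. This character gives a $\Gamma$-equivariant line bundle on the $\Gamma$-orbit of $f$. Restricting the action to $Z$, we get a line bundle $\mc{E}_{\varphi}$ on $\mc{X}_{\varphi}$.

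\begin{thm}\label{thm:cat}
There is an equivalence
\[
\Rep_{\mf{c}} \cong \bigoplus_{\varphi} \Rep(A_{\varphi}),
\]
where $\varphi$ runs through the elements of $\Phi(G)_{\mr{sp}}$ with the given $\varphi_0$. If $\pi$ corresponds to $\rho \in \Rep(A_{\varphi})$, then $\mc{S}_{\pi}$ is supported on $\mc{X}_{\leq \varphi}$, and $\mc{S}_{\pi}|_{\mc{X}_{\varphi_0}}$ is functorially isomorphic to $\mc{E}_{\varphi} \otimes V(\rho)$ extended by zero.
\end{thm}
\begin{proof}
Let $\pi \in \Rep_{\mf{c}}$ be irreducible. By (L2), a shift of $\pi$ is a summand of $\Ch(\IC_x)$ for some $x \in \mf{c}$. Let $(i,j,v)$ represent $x$. By (Z2), (B2) and Lemma \ref{lem:block}, the sheaf $\mc{S}_{\pi}$ is supported on the conjugates of the parameters $(s,e',f')$ with
\begin{equation}\label{eq:supp}
e' \in \ol{\Ad(H)e}, \qquad (i,j) \text{ on the graph of } f' \colon \Pi \to \Pi .
\end{equation}
The second condition confines $f'$ to one coset of $H^{\circ}$, because $\pi_0(H)$ acts freely on $\Pi$.

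Let $\mc{U} \subset \mc{X}$ be the open substack of the conjugates of the $(s,e',f')$ with $e' \in \mf{u}$. It contains $\mc{X}_{\varphi_0}$ as a closed substack. By \eqref{eq:supp} for the cells smaller than $\mf{c}$, the representations in those cells give zero on $\mc{U}$.

We shift the objects of $\mc{J}_{\mf{c}}$ and identify them with bimodules as in Proposition \ref{prop:cellG}. A trace and its cyclic symmetry depend only on the $\QCoh(\mc{X})$-linear category and the endofunctors. So we can compute $\Ch^{\mr{spec}}$ after the equivalence (B1). It becomes the Hochschild homology of $\prod_{\Pi} \msc{A}$ relative to $\mc{X}$, with coefficients in the given bimodule twisted by $f$, and the cyclic symmetry becomes the rotation of tensor factors. For $M \in \mc{J}_{\mf{c}}$, this complex lies in degrees $\leq 0$ on $\mc{U}$. Its cohomology in degree $0$ is given by the underived pullback and the underived coinvariants. The underived preimage of the orbit of $e$ in $\mc{X}$ is $\mc{X}_{\varphi_0}$. Hence (Z2) and (Z3) give
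\begin{equation}\label{eq:top}
\mc{S}_{H^n \Ch(M)}|_{\mc{U}}=0 \quad (n>0), \qquad \mc{S}_{H^0 \Ch(M)}|_{\mc{U}} \cong Q(M),
\end{equation}
where $Q(M)$ is pushed forward from $\mc{X}_{\varphi_0}$.

Let $d$ be the degree which defines $P$ in (L2), after our shift. Since $Q(M_0) \neq 0$, some irreducible $\pi \in \Rep_{\mf{c}}$ with $\mc{S}_{\pi}|_{\mc{U}} \neq 0$ occurs in degree $0$. So $d \geq 0$. By (L2) this $\pi$ also occurs in degree $d$, so $d \leq 0$ by \eqref{eq:top}. Therefore $d=0$, and we have a natural isomorphism
\begin{equation}\label{eq:PQ}
\mc{S}_{P(M)}|_{\mc{U}} \cong Q(M).
\end{equation}

The fiber of the truncation map $M * N \to M \otimes N$ in $\msc{H}_{\mf{c}}$ is a successive extension of objects $M'[n]$ with $M' \in \mc{J}_{\mf{c}}$ and $n \geq 1$. So this map induces an isomorphism on the $\mf{c}$-part of $H^0 \Ch$. Hence \eqref{eq:cyc} gives isomorphisms $P(M \otimes N) \cong P(N \otimes \phi M)$. By (Z2), they correspond to the isomorphisms $c$ under \eqref{eq:PQ}.

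Consider the homomorphism of algebras $\End(P(M_0)) \to \End(Q(M_0))$ given by \eqref{eq:PQ}. Its image contains $\End_{\Gamma}(Q(M_0))$ by the second claim of Proposition \ref{prop:trace}. By (L2) and the first claim of that proposition, the source has the same dimension as this subalgebra. So we get an isomorphism
\[
\End(P(M_0)) \cong \End_{\Gamma}(Q(M_0)).
\]
The representation $P(M_0)$ contains every simple object of $\Rep_{\mf{c}}$. The bundle $Q(M_0)$ contains every simple $\Gamma$-equivariant bundle on $\wt{Z}_1$ whose fibers are genuine representations of the groups $\wh{A}_f$. Hence $\pi \mapsto \mc{S}_{\pi}|_{\mc{U}}$ lifts to an equivalence from $\Rep_{\mf{c}}$ to the category of such bundles.

Taking fibers and dividing by the characters $\chi_{\varphi}$, we identify the latter category with $\bigoplus_{\varphi} \Rep(A_{\varphi})$. The $Z$-equivariant bundle attached to $\rho$ is $\mc{E}_{\varphi} \otimes V(\rho)$. Finally, if an irreducible $\pi$ corresponds to a representation of $A_{\varphi}$, then the support of $\mc{S}_{\pi}$ contains $\mc{X}_{\varphi}$. So the locus \eqref{eq:supp} is $\mc{X}_{\leq \varphi}$.
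\end{proof}

Theorem \ref{thm:A} follows by summing over the $\phi$-stable cells.

\section{Langlands correspondence for finite fields}

\begin{thm}\label{thm:LC}
\begin{enumerate}
\item There is a unique map $\mc{L}_G \colon \Irr(G(k)) \to \Phi(G)_{\mr{sp}}$ such that $\mc{X}_{\varphi} \subset \Supp \mc{S}_{\pi} \subset \mc{X}_{\leq \varphi}$ for $\varphi=\mc{L}_G(\pi)$.
\item For each $\varphi \in \Phi(G)_{\mr{sp}}$, there is $\pi_0 \in \mc{L}_G^{-1}(\varphi)$ such that $\mc{S}_{\pi_0}|_{\mc{X}_{\varphi}}$ is a line bundle.
\item For each such $\pi_0$, there is a unique map $\mc{L}_G^{-1}(\varphi) \to \Irr(A_{\varphi})$, $\pi \mapsto \rho_{\pi}$, such that
\[
\mc{S}_{\pi}|_{\mc{X}_{\varphi}} \cong \mc{S}_{\pi_0}|_{\mc{X}_{\varphi}} \otimes V(\rho_{\pi}).
\]
This map is bijective.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\pi$ correspond to $(\varphi,\rho)$ under Theorem \ref{thm:cat}. Then $\varphi$ satisfies the inclusions in the first claim. If $\varphi'$ also does, then each of $\varphi_0$ and $\varphi'_0$ lies in the closure of the orbit of the other, so they are conjugate. The support of $\mc{S}_{\pi}$ meets $\mc{X}_{\varphi_0}$ exactly in $\mc{X}_{\varphi}$. Hence $\varphi'=\varphi$.

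The representations $\pi_0$ in the second claim are those corresponding to characters $\rho_0$ of $A_{\varphi}$. Then $\rho_{\pi}=\rho \otimes \rho_0^{-1}$ gives a bijection as in the third claim.

For the uniqueness, assume that $V(\rho) \cong V(\rho')$, and let $a \in A_{\varphi}$. By Lemma \ref{lem:lift}, some point of $\mc{X}_{\varphi}$ has an automorphism lifting $a$. Taking its traces on the two fibers, we see that the characters of $\rho$ and $\rho'$ agree at $a$. Hence $\rho \cong \rho'$.
\end{proof}

\begin{rem}
If $e$ is regular in $\mf{h}$, the Whittaker datum provides $\pi_0$. Indeed, by (Z3) and Theorem \ref{thm:cat}, exactly one constituent of the Gelfand--Graev representation lies in $\mc{L}_G^{-1}(\varphi)$, and it gives the trivial line bundle on $\mc{X}_{\varphi}$.
\end{rem}

\begin{rem}
The labels $\mf{o}$, $\mf{c}$ and $\beta$ of \cite{Ima} record the monodromy, the cell and the block of an $\IC_x$ such that $\pi$ occurs in $P(\IC_x)$. By \eqref{eq:supp}, these data give $\varphi_0$ and $\mc{X}_{\leq \varphi}$ in our construction as well. The remaining labels in \cite{Ima} are defined through a tensor equivalence from \cite{BFO}, and we do not compare them with ours. The next section is independent of them.
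\end{rem}

\section{Relation with Imai's conjecture}\label{sec:conj}

Let $\pi$ be irreducible with parameter $(\varphi,\rho_{\pi})$. In our notation, \cite[Conjecture 6.1]{Ima} makes the following two assertions.
\begin{enumerate}
\item[(a)] The sheaf $\mc{S}_{\pi}$ is supported on the part of the connected component of $\varphi$ where the monodromy lies in $\ol{\Ad(\wh{G})e}$.
\item[(b)] Its restriction to $\mc{X}_{\varphi_0}$ is the vector bundle given by the representation $\Ind_{A_{\varphi}}^{\ol{A}} \rho_{\pi}$ of $Z$.
\end{enumerate}

\begin{thm}
Assertion (a) holds for every $G$. Assertion (b) holds for $G=\GL_n$. It fails whenever $\wt{A}_1$ has more than one $\ol{A}$-conjugacy class. It also fails for the trivial representation of $\SL_2(k)$, although $\ol{A}$ is trivial in that case.
\end{thm}
\begin{proof}
Assertion (a) follows from Theorem \ref{thm:cat}, since $\mc{X}_{\leq \varphi}$ is connected. The bundle in (b) has positive rank on all of $\mc{X}_{\varphi_0}$, whereas $\mc{S}_{\pi}$ is non-zero on only one $\mc{X}_{\varphi}$ in it. This proves the first failure.

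Let $G=\GL_n$. Then $Z=K$ is an extension of a product of general linear groups by a unipotent group, and we must show that $\mc{E}_{\varphi}$ is trivial. Every central extension of such a group by $\mb{G}_{\mr{m}}$ splits. So $\wt{K}$ has a character $\chi$ which is the identity on $\Lambda^{\times}$. On the other hand,
\[
b^{-1}\gamma \mapsto \det \Bigl( b^{-1} \Bigm| \bigoplus_y L_y \Bigr)
\]
is an $f$-invariant character of $\wt{K}$ of positive weight on $\Lambda^{\times}$. Hence the class of $f(\chi)\chi^{-1}$ in the coinvariants $X^*(K)_f$ is torsion. This group is torsion-free, because $f$ permutes the determinants of the factors, which form a basis of $X^*(K)$. So we can choose $\chi$ to be $f$-invariant. Its kernel embeds $K \rtimes Z$ in $\Gamma$. This subgroup acts transitively on $\wt{Z}_1$, and the stabilizer of $f$ in it consists of the elements \eqref{eq:kernel}. Therefore $\mc{E}_{\varphi}$ is trivial.

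Let $G=\SL_2$. The trivial representation $\mbf{1}$ has $\varphi_0=(1,0)$, so (b) predicts the trivial line bundle. Consider the point $(1,0,f)$, where $f=\mr{diag}(1,-1)\sigma$. Its automorphism group is the normalizer $N(\wh{T})$ of $\wh{T}$ in $\mr{PGL}_2$. The functor $\Ch$ sends the unit of $\msc{H}_1$ to the sum of $\mbf{1}$ and the Steinberg representation $\pi_{\mr{st}}$. By (Z2), the sheaf $\mc{S}_{\mbf{1}} \oplus \mc{S}_{\pi_{\mr{st}}}$ is the direct image of the structure sheaf from the stack of unipotent parameters with values in $\wh{B}$.

As $q$ is not an eigenvalue of $\Ad(f)$, the monodromy vanishes near our point. There the map to $\mc{X}$ is an \'etale double cover, whose fiber consists of the two Borel subgroups normalized by $f$. So the fiber of $\mc{S}_{\mbf{1}} \oplus \mc{S}_{\pi_{\mr{st}}}$ is the regular representation of $N(\wh{T})/\wh{T}$. The representation $\pi_{\mr{st}}$ is the unipotent part of the Gelfand--Graev representation, so $\mc{S}_{\pi_{\mr{st}}}$ has trivial fiber by (Z3). Hence the fiber of $\mc{S}_{\mbf{1}}$ is the non-trivial character, which contradicts (b).
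\end{proof}

\end{document}
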